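\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,width=150mm,top=25mm,bottom=25mm,centering]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\eorb}{e_{\mathrm{orb}}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\ff}{\mathbf f}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fh}{\mathfrak h}
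\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}

\begin{document}

\title[The orbifold BMY inequality when $K^2=0$]{The Bogomolov--Miyaoka--Yau inequality for symplectic 4-orbifolds with $K^2=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed symplectic $4$-orbifold with isolated singularities and $K^2=0$ has nonnegative orbifold Euler characteristic whenever $K$ or $-K$ is nef. This is the sharp orbifold Bogomolov--Miyaoka--Yau inequality on the line $K^2=0$. We also show that Miyaoka's bound for ADE configurations on properly elliptic surfaces with $p_g>0$ holds for spheres that are only smoothly embedded. In particular, for $n\geq3$ the elliptic surface $E(n)$ contains at most $8n$ disjoint smooth $(-2)$-spheres. Both results come from an existence theorem for instantons of large rank and small energy.
\end{abstract}

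\maketitle

\section{Introduction}

The orbifold Euler characteristic of a closed $4$-orbifold $X$ with isolated singularities and isotropy groups $\Gamma_p$ is
\[
\eorb(X)=e(X)-\sum_{p\in\operatorname{Sing}(X)}\Bigl(1-\frac1{|\Gamma_p|}\Bigr).
\]
When $X$ is a projective surface, the orbifold Bogomolov--Miyaoka--Yau (BMY) inequality $K_X^2\leq3\eorb(X)$ holds if $K_X$ is nef \cite{Miy84}, and $\eorb(X)\geq0$ holds if $-K_X$ is nef \cite{KM99}. Jo and Park asked for symplectic versions of both statements \cite[Questions 1.3 and 1.4]{JP26}, and they settled the following case.

\begin{theorem}[{\cite[Theorem 1.6]{JP26}}]\label{thm:JP}
A closed symplectic $4$-orbifold $X$ with isolated singularities and $K_X=0\in H^2(X;\Q)$ satisfies $\eorb(X)\geq0$.
\end{theorem}

Their proof rests on the bound $b_2^+\leq3$ of Bauer and Li \cite{Bau08,Li06} and on the lattice theory of K3 surfaces. Neither tool is available when $K_X\neq0$, where the Betti numbers are unbounded.

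We treat the whole line $K_X^2=0$. Let $\rho:M\to X$ be the minimal symplectic resolution of $(X,\omega)$, and let $\nu=\pm1$. We say that $\nu K_X$ is \emph{nef} if $\nu K_X\cdot[\omega]\geq0$ and $\nu\rho^*K_X\cdot C\geq0$ for every symplectic $(-1)$-sphere $C\subset M$. For a projective surface this follows from nefness in the usual sense.

\begin{theorem}\label{thm:main}
Let $X$ be a closed, effective symplectic $4$-orbifold with isolated singularities and $K_X^2=0$. If $K_X$ or $-K_X$ is nef, then
\[
\eorb(X)\geq0.
\]
\end{theorem}

Thus both algebraic inequalities hold in the symplectic category when $K_X^2=0$, for all quotient singularities and all values of $b_2^+$. Equality holds for $(\Sigma_g\times T^2)/\Z_2$, where $\Z_2$ acts by the hyperelliptic involution and by $-1$. The case in which $X$ has no singular points is \cite[Conjecture 4.9]{Li15}; see also \cite{BL05}. That case only concerns manifolds with large $b_1$. The orbifold inequality already restricts simply connected manifolds, and our second result shows that the restriction is smooth in nature.

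An \emph{ADE configuration} is a union of smoothly embedded $(-2)$-spheres meeting transversely according to a connected Dynkin diagram. If the diagram has $\ell$ vertices and corresponds to $\Gamma\subset\mathrm{SU}(2)$, we put
\[
\delta:=\ell+1-\frac1{|\Gamma|}.
\]

\begin{theorem}\label{thm:spheres}
Let $S$ be a minimal K\"ahler elliptic surface of Kodaira dimension one with $p_g>0$. Every collection of disjoint ADE configurations in $S$ satisfies $\sum_p\delta_p\leq e(S)$.
\end{theorem}

For holomorphic spheres this is Miyaoka's bound \cite{Miy84}. The surface $E(n)$ has $b_2^-=10n-1$ and $e=12n$, and it admits a fibration with $2n$ fibers of type $I_0^*$. We obtain the following.

\begin{corollary}
For $n\geq3$, the maximal number of disjoint smoothly embedded $(-2)$-spheres in $E(n)$ is $8n$.
\end{corollary}

Both theorems follow from our third result. An \emph{instanton} is a unitary connection whose trace-free curvature is anti-self-dual. In rank $N$ its \emph{energy} is $\kappa=c_2-\frac{N-1}{2N}c_1^2$. We write $\chi_h=\frac12(1-b_1+b_2^+)$ and $\Lambda=H^2(M;\Z)/\mathrm{tor}$. A class is \emph{effective} if it is a possibly empty sum of classes of $J$-holomorphic curves.

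\begin{theorem}\label{thm:instantons}
Let $(M,\omega)$ be a closed, connected symplectic $4$-manifold with $b_2^+>1$, whose canonical class $K\in\Lambda$ satisfies $K\neq0$ and $K^2=0$. Let $J$ be a compatible almost complex structure such that $K\cdot C\geq0$ for every $J$-curve $C$. Put
\[
\cE:=\{L\in\Lambda: L\text{ and }K-L\text{ are effective, and }L^2\geq K\cdot L\},\qquad I:=\Lambda\cap\operatorname{span}_\Q\cE .
\]
Then there is $c_0\in\Lambda$ with the following property. For every $N\geq2$, every $y\in I^\perp$ and every Riemannian metric, $M$ carries an instanton of rank $N$ with
\[
c_1\in c_0+y+I,\qquad \kappa\leq\frac{N-1}{2N}\bigl(N\chi_h+K\cdot c_0+2\bigr).
\]
\end{theorem}

On $E(n)$, with $c_0$ a section, the right side is $(N^2-1)n/2N$. This is the energy at which the moduli space has dimension zero, so the bound cannot be lowered.

\subsection*{Outline of the proofs}
By Theorem \ref{thm:instantons}, the energy per unit rank is at most $e(M)/24+O(1/N)$. We choose $c_1/N$ near an ADE configuration to be the slope of the tautological bundle on the corresponding ALE space. The index theorem of Kronheimer--Nakajima \cite{KN90} then forces energy about $\delta/24$ per unit rank to concentrate there. This gives $\sum\delta_p\leq e(M)$.

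For Theorem \ref{thm:main}, we show that a multiple of $\nu K_X$ is represented by symplectic tori in the smooth locus. The cyclic cover branched along them has only rational double points. It plays the role that Chen's Calabi--Yau cover \cite{Che20} plays in \cite{JP26}.

Theorem \ref{thm:instantons} is proved by induction on the rank. We count modulo two the instantons that carry a triangular system of harmonic spinors. A one-dimensional space of $\mathrm{PU}(n)$ monopoles relates the counts in ranks $n$ and $n-1$. Its reducible ends come from Taubes's canonical solution. We perturb the equations so that no other reducible solution and no bubbling occurs. Hence no gluing theorem is needed.

The monopole cobordism is due to Pidstrigach--Tyurin \cite{PT95} and was developed by Feehan--Leness \cite{FL01}, who also proposed to deduce the BMY inequality from instantons of small energy \cite{FL24}. Zentner \cite{Zen09} described the reducible loci in higher rank, and showed that $\mathrm U(k)$ monopoles with $k>1$ can be perturbed away on K\"ahler surfaces with $b_2^+>1$. Induction on the rank appears in algebraic geometry in work of Mochizuki \cite{Moc09}. Our perturbations are modeled on those of Kronheimer \cite{Kro05}. The existence theorem is suggested by the prediction of Mari\~no--Moore \cite{MM98} and by the rigid bundles on elliptic surfaces \cite{Fri95}.

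\vspace{2mm}
We do not prove the orbifold BMY inequality when $K_X^2>0$, and the method does not appear to reach it. The equality case suggests the following question.

\begin{question}
Suppose that $\eorb(X)=0$ in Theorem \ref{thm:main}. Does $X$ have a smooth finite cover branched only along symplectic tori and singular points?
\end{question}

Section \ref{sec:prelim} collects background. Section \ref{sec:main} deduces Theorems \ref{thm:main} and \ref{thm:spheres} from Theorem \ref{thm:instantons}. Section \ref{sec:reducible} controls reducible monopoles, and Section \ref{sec:induction} proves Theorem \ref{thm:instantons}.

\section{Preliminaries}\label{sec:prelim}

Except in Section \ref{subsec:ALE}, $(M,\omega,J)$ is as in Theorem \ref{thm:instantons} and has volume one. We identify homology and cohomology by Poincar\'e duality. For bundles $V,W$ and a class $a$, put
\[
\chi(V,W):=\int_M\ch(V^*)\ch(W)\bigl(1-\tfrac12K+\chi_h[\mathrm{pt}]\bigr),\qquad \chi(a):=\chi_h+\tfrac12(a^2-K\cdot a).
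\]
A bundle $E$ of rank $n$ satisfies $2n\kappa(E)=n^2\chi_h-\chi(E,E)$. Its \emph{slope} is $\mu(E)=c_1(E)/n$.

\subsection{Curves and the Seiberg--Witten equations}
We use Zariski's lemma \cite[III.8.2]{BHPV04}, whose proof needs only positivity of intersections. Let $D$ be an effective sum of $J$-curves that is orthogonal to each of its components. Then every rational combination of these components has nonpositive square. The square vanishes only for combinations of the connected components of $D$, taken with their multiplicities in $D$.

\begin{lemma}\label{lem:isotropic}
The set $\cE$ is finite, contains $0$ and $K$, and is orthogonal to every $J$-curve $C$ with $K\cdot C=0$. In particular, $I$ is isotropic.
\end{lemma}

\begin{proof}
Effective classes of bounded area form a finite set, and $K$ is effective by \cite{Tau94,Tau96}. Let $L\in\cE$, and let $D$ be the sum of effective representatives of $L$ and $K-L$. Since $K^2=0$ and $K$ is nonnegative on curves, $K$ vanishes on each component of $D$. Thus $L^2\geq K\cdot L=0$, and $L$ is a combination of the connected components of $D$. A curve $C$ with $K\cdot C=0$ is either a component of $D$ or disjoint from $D$. In both cases $L\cdot C=0$. Every class in $\cE$ is a sum of such curves.
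\end{proof}

The class $[\omega]$ is positive on $\cE-\{0\}$. Hence some primitive element of $\operatorname{Hom}(I,\Z)$ is positive on this set, and it extends to $\Lambda$. We may therefore fix $c_0\in\Lambda$ and $\ff\in I$ with
\begin{equation}\label{eq:c0}
c_0\cdot\ff=1,\qquad c_0\cdot L>0\quad(L\in\cE-\{0\}).
\end{equation}

We now replace $(\omega,J)$ by a nearby compatible pair such that
\begin{equation}\label{eq:generic}
a\cdot[\omega]\neq0\quad\text{for every nonzero }a\in H^2(M;\Q),
\end{equation}
and we keep the old $\cE$. By Gromov compactness, if $L$ and $K-L$ are effective for the new $J$, then they are effective for the old one.

Let $S^\pm$ be the canonical spinor bundles, and let $\cD_A$ be the canonical Dirac operator coupled to a unitary connection $A$ on $E$. Its index is $\chi(\C,E)$. Write $\cF_A$ for the section of $\operatorname{Herm}_0(S^+)\otimes\operatorname{Herm}(E)$ given by Clifford multiplication by $F_A^+$. Then
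\begin{equation}\label{eq:weitz}
\cD_A^*\cD_A=\nabla_A^*\nabla_A+\cF_A+(\text{a fixed endomorphism of }S^+).
\end{equation}
Let $q(\Phi)$ be the projection of $\Phi\Phi^*$ to $\operatorname{Herm}_0(S^+)\otimes\operatorname{Herm}(E)$. A subscript $0$ denotes the part that is trace-free on $E$. If $\Phi$ has singular values $\sqrt a,\sqrt b$, then $|q(\Phi)|^2=(a+b)^2-\frac12(a^2+b^2)$ and $|\tr_Eq(\Phi)|^2=\frac12(a-b)^2$. In rank at least two it follows that
\begin{equation}\label{eq:quadratic}
|\tr_Eq(\Phi)|\leq|q(\Phi)|,\qquad \langle q(\Phi)_0\Phi,\Phi\rangle=|q(\Phi)_0|^2\geq\tfrac14|\Phi|^4 .
\end{equation}
For a connection $B$ on a line bundle of class $a$, let $\fh(a)$ be the harmonic part of $\cF_B$. We extend $\fh$ linearly to $H^2(M;\Q)$, where it is injective by \eqref{eq:generic}.

\begin{proposition}\label{prop:SW}
For each $L\in\Lambda$ there is a smooth section $\eta_L$ of $\operatorname{Herm}_0(S^+)$, with harmonic part different from $\fh(L)$, such that the equations
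\begin{equation}\label{eq:SW}
\cD_B\phi=0,\qquad\cF_B=q(\phi)+\eta_L
\end{equation}
on line bundles $\cL$ of class $L$ have the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There are finitely many solutions up to gauge, and none unless $L\in\cE$.
\item For $L=0$ there is exactly one solution. It is nondegenerate, and $B$ is the trivial connection.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\varpi=\operatorname{diag}(1,-1)$ on $S^+=\C\oplus K^{-1}$. By \cite[Theorem 1.3]{Tau96}, if the perturbation $-r\varpi$ has solutions for arbitrarily large $r$, then the integral class $c_1(\cL)$ is represented by a $J$-curve. If $L=0$, or if $L$ is not effective, take $\eta_L=-r\varpi$ with $r$ large. Then (b) is Taubes's computation \cite{Tau94}. If $K-L$ is not effective, take the charge conjugate of the choice for $K-L$. Otherwise take $\eta_L$ generic. The expected dimension $L^2-K\cdot L$ is then zero for $L\in\cE$ and negative for $L\notin\cE$.
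\end{proof}

We call the solution in (b) the \emph{canonical solution}.

\subsection{Compactness}
Fix $p>4$. Connections and spinors are of class $W^{1,p}$, and equations take values in $L^p$. In rank at least two, a connection on the determinant line bundle is always fixed, and gauge transformations have determinant one. The bundle \emph{at level $\ell\geq0$} of $E$ has the same rank and determinant as $E$ and has $c_2=c_2(E)-\ell$.

\begin{lemma}\label{lem:moser}
If $\cD_A\psi=f$ and $\langle\cF_A\psi,\psi\rangle\geq-C|\psi|^2$, then
$\|\psi\|_{L^\infty}+\|\nabla_A\psi\|_{L^2}\leq C'(\|\psi\|_{L^2}+\|f\|_{L^\infty})$, where $C'$ depends only on $C$ and the background geometry.
\end{lemma}

\begin{proof}
Put $w=(|\psi|^2+\|f\|_{L^\infty}^2)^{1/2}$. Testing \eqref{eq:weitz} against $w^{2a}\psi$ for $a\geq0$ gives
\[
\int w^{2a}\bigl(|\nabla_A\psi|^2+2a|dw|^2\bigr)\leq C''(1+a)\int w^{2a+2}.
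\]
Since $|dw|\leq|\nabla_A\psi|$, Moser iteration applies.
\end{proof}

Let $A_i$ be connections at various levels of $E$ with $\cF_{A_i}$ uniformly bounded. By the Chern--Weil formula, the levels and the norms $\|F_{A_i}\|_{L^2}$ are bounded. Uhlenbeck's theorems \cite{Uhl82,Uhl85} then give the following; see \cite[Section 3]{Kro05}. After passing to a subsequence and changing gauge, the $A_i$ converge weakly in $W^{1,p}_{\mathrm{loc}}$ outside a finite set. The limit extends to a $W^{1,p}$ connection at the same or a higher level. If the level is the same, the convergence holds on all of $M$.

Let $\psi_i$ be spinors with $\|\psi_i\|_{L^2}$ and $\|\cD_{A_i}\psi_i\|_{L^\infty}$ bounded. By Lemma \ref{lem:moser} and elliptic estimates, a subsequence converges boundedly, and locally uniformly outside the finite set. In particular, $L^2$ norms pass to the limit. The same is true of parallel projections, and the first Chern classes of their images are preserved. This is the meaning of \emph{convergence} below.

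If $\cF_{A_i}$ and $\cD_{A_i}\psi_i$ also converge almost everywhere, then the limit satisfies the limiting equations on all of $M$. If moreover the level does not jump, then the convergence is strong in $W^{1,p}$.

\subsection{Transported sections}
Let $\Phi$ be a section of $S\otimes E$, where $S$ is a fixed Hermitian bundle. Choose an isotopy $h_t$ of $M$ with $h_0=\mathrm{id}$, and a smooth section $f$ of $S^*$ with $|f|\leq1$. Define $\sigma(h_1(x))\in E$ to be the parallel transport of
\[
f(x)\Phi(x)\big/\sqrt{1+|\Phi(x)|^2}
\]
along $t\mapsto h_t(x)$. We call $\sigma$ a \emph{transported section} of $\Phi$.

It satisfies $|\sigma|\leq1$ and is gauge equivariant. It depends smoothly on $(A,\Phi)$ in the $C^0$ norms, so its derivative is a compact operator from $W^{1,p}$ to $L^p$. Along a convergent sequence it converges almost everywhere, because almost every path $h_t(x)$ misses a given finite set.

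The \emph{span} of $\Phi$ is the smallest parallel subbundle $V\subset E$ such that $\Phi$ is a section of $S\otimes V$. It is \emph{full} if $V=E$. Every smooth path has the form $h_t(x)$. A countable dense set of pairs $(h_t,f)$ therefore gives transported sections $\sigma_1,\sigma_2,\dots$ that span $V$ at every point, for every $(A,\Phi)$. Put
\begin{equation}\label{eq:Q}
H_m:=m\sum_{i\leq m}\sigma_i\sigma_i^*,\qquad Q_m:=H_m(1+H_m)^{-1}.
\end{equation}
Then $Q_m$ increases pointwise to the orthogonal projection $\Pi_V$.

\subsection{ALE spaces}\label{subsec:ALE}
Let $Z$ be the minimal resolution of $\C^2/\Gamma$, where $\Gamma\subset\mathrm{SU}(2)$ is finite, with a hyperk\"ahler ALE metric \cite{Kro89}. It is diffeomorphic to an open regular neighborhood of the corresponding ADE configuration. Its intersection form is negative definite, and $\int_Z\hat A=\frac1{12}\int_Zc_2=\delta/12$. An anti-self-dual connection of finite energy on $Z$ is asymptotic to a representation of $\Gamma$.

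\begin{theorem}[{\cite[Section 2 and Appendix]{KN90}}]\label{thm:KN}
Let $V\to Z$ carry an anti-self-dual unitary connection of finite energy, asymptotic to a multiple of the regular representation. Then the space of $L^2$ harmonic spinors with values in $V$ has dimension
\[
-\int_Z\ch_2(V)-\frac{\delta}{12}\operatorname{rank}V .
\]
The tautological bundle $\cR$, of rank $|\Gamma|$, carries such a connection, and this dimension is zero for $V=\cR\otimes\cR^*$.
\end{theorem}

On $Z$ we define $\kappa$ by the Chern--Weil integral.

\begin{lemma}\label{lem:local}
Every instanton of finite energy on a bundle $E\to Z$ of rank $N$ satisfies
\[
\frac{\kappa(E)}N\geq\frac\delta{24}+\frac12\bigl(\mu(E)-\mu(\cR)\bigr)^2 .
\]
\end{lemma}

\begin{proof}
Give $\det E$ a connection with $L^2$ harmonic curvature, which is anti-self-dual. Then Theorem \ref{thm:KN} applies to $E\otimes\cR^*$. Dividing the dimension by $N|\Gamma|$ gives
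\[
\frac{\kappa(E)}N+\frac{\kappa(\cR)}{|\Gamma|}-\frac12\bigl(\mu(E)-\mu(\cR)\bigr)^2-\frac\delta{12}\geq0 .
\]
Equality holds for $E=\cR$, so $\kappa(\cR)/|\Gamma|=\delta/24$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:spheres}}\label{sec:main}

In this section we assume Theorem \ref{thm:instantons}. We first bound ADE configurations.

\begin{proposition}\label{prop:ADE}
Let $M$ be as in Theorem \ref{thm:instantons}. A possibly empty collection of disjoint ADE configurations in $M$, whose spheres are orthogonal to $I$, satisfies $\sum_p\delta_p\leq e(M)$.
\end{proposition}

\begin{proof}
Let $\mu_0$ be the rational combination of the spheres that restricts to $\mu(\cR_p)$ near the $p$-th configuration. For each $N$, choose an integral combination $y$ of the spheres with $y=N\mu_0+O(1)$. Then $y\in I^\perp$.

Fix $N$. Choose metrics $g_i$ on $M$ for which neighborhoods of the configurations are isometric to compact domains exhausting the ALE spaces $Z_p$. Theorem \ref{thm:instantons} gives a $g_i$-instanton of rank $N$ for each $i$. A subsequence converges, outside finitely many points, to instantons on bundles $E_p\to Z_p$ with
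\[
\sum_p\kappa(E_p)\leq\tfrac12N\chi_h+O(1),\qquad c_1(E_p)=(c_0+y)|_{Z_p}.
\]
Here we used that $I$ restricts to zero on $Z_p$. Thus $\mu(E_p)=\mu(\cR_p)+O(1/N)$. By Lemma \ref{lem:local}, letting $N\to\infty$ gives $\sum_p\delta_p\leq12\chi_h$. Since $K^2=0$, we have $12\chi_h=e(M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spheres}]
The K\"ahler structure satisfies the hypotheses of Theorem \ref{thm:instantons}. By Lemma \ref{lem:isotropic} and the Hodge index theorem, $I\subset\Q K$. Let $\Sigma$ be a smooth $(-2)$-sphere. The reflection in $\Sigma$ is induced by a diffeomorphism, so it preserves $K$ up to sign \cite{FM97}. As $K$ is isotropic and nonzero, it is not a multiple of $\Sigma$. Hence $K\cdot\Sigma=0$, and Proposition \ref{prop:ADE} applies.
\end{proof}

To pass to arbitrary quotient singularities, we need a symplectic form of abundance.

\begin{proposition}\label{prop:tori}
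Let $X$ be a closed, connected symplectic $4$-orbifold with isolated singularities. Suppose that $K_X\neq0$ in $H^2(X;\Q)$, that $K_X^2=0$, and that $\nu K_X$ is nef. Then for arbitrarily large $m$, the $\nu m$-th power of the canonical orbifold line bundle has a section that vanishes transversely along a nonempty disjoint union $T$ of symplectic tori of square zero in the smooth locus.
\end{proposition}

\begin{proof}
Choose a compatible $J$ that is standard on small Darboux balls around the singular points and generic outside them. It lifts to the minimal resolution $\rho:M\to X$. There it is compatible with a symplectic form that is K\"ahler over the balls; compare \cite{CFM08}. Let $\Sigma=\bigcup\Sigma_i$ be the exceptional set. Then $\rho^*K_X=K_M+\Delta$, where $\Delta=\sum a_i\Sigma_i$ and $a_i\geq0$. Put $P=\nu\rho^*K_X$.

Every irreducible curve $C\not\subset\Sigma$ leaves the balls, so it has positive $\rho^*\omega$-area and nonnegative index. If its geometric genus is $g$, then $K_M\cdot C\leq g-1$, and adjunction gives $C^2\geq g-1$. In particular, if $C^2<0$, then $C$ is an embedded $(-1)$-sphere.

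\smallskip
\emph{Step 1: a positive multiple of $P$ is effective.}
Suppose first that $K_M$ is effective. Then so is a multiple of $\rho^*K_X$. This class is nonzero and orthogonal to $\Sigma$, so it is not supported on $\Sigma$. Thus $K_X\cdot[\omega]>0$ and $\nu=1$, and we are done.

Otherwise $b_2^+=1$, and $P\cdot\rho^*[\omega]>0$ by the light cone lemma. Let $\mathrm{wc}(A)$ be the wall-crossing number of the spin$^c$ structure with first Chern class $2A-K_M$. If $\mathrm{wc}(A)\neq0$, then $A$ or $K_M-A$ is effective \cite{Tau96}. Taubes's invariant for $A=0$ is $\pm1$, and $K_M$ is not effective, so $\mathrm{wc}(0)\neq0$.

By \cite{LL95}, when $A^2\geq K_M\cdot A$, the number $\mathrm{wc}(A)$ is given up to sign by a fixed homogeneous polynomial of degree $b_1/2$ in the numbers $(2A-K_M)\gamma\gamma'$, where $\gamma,\gamma'\in H^1(M;\Z)$. The classes $\gamma\gamma'$ vanish on spheres. An integral multiple $A=mP$ has $A^2=K_M\cdot A=0$, and therefore
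\[
\mathrm{wc}(A)=\pm(2\nu m-1)^{b_1/2}\,\mathrm{wc}(0)\neq0.
\]
For large $m$ the class $K_M-A$ has negative area. Hence $A$ is effective.

\smallskip
\emph{Step 2: the shape of the divisor.}
Let $D$ be an effective representative of a positive multiple of $P$. The class $P$ is nonnegative on every curve. Indeed, it vanishes on $\Sigma$, it is nonnegative on $(-1)$-spheres by hypothesis, and it is nonnegative on curves of nonnegative square by Step 1. Since $P^2=0$, it vanishes on every component of $D$. Also, each connected component of $\Sigma$ is either contained in $D$ or disjoint from $D$.

A component $C$ of $D$ with $C^2\geq0$ has $C^2=0$ and meets no other component. It is therefore disjoint from $\Sigma$ and has $K_M\cdot C=0$, so it is an embedded torus. Every other component $C\not\subset\Sigma$ is a $(-1)$-sphere with $\Delta\cdot C=1$, so it meets $\Sigma$. If two such spheres met, their union would be a connected component of $D$ by Zariski's lemma, which is absurd. Thus the support of $D$ is smooth outside $\Sigma$.

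\smallskip
\emph{Step 3: smoothing.}
Write $D=\sum m_CC$. For each component, choose a section $s_C$ of a line bundle that vanishes transversely along $C$ and is holomorphic near $\Sigma$. Then $\prod s_C^{m_C}$ is a section of a line bundle of degree zero on every component of $D$.

Quotient singularities are rational, so this bundle is holomorphically trivial near $\Sigma$. The trivialization extends smoothly over a neighborhood of $D$, because the degrees vanish. We obtain a function $f$ with zero divisor $D$. It is holomorphic near $\Sigma\cap D$. Elsewhere it has the local form $uw^{m_C}$, where $w$ is a normal coordinate and $u\neq0$.

For small generic $t\neq0$, the level set $f^{-1}(t)$ is a closed surface homologous to $D$ and disjoint from $D\cup\Sigma$. Near $\Sigma$ it is holomorphic. Elsewhere $d\log f=m_C\,dw/w+O(1)$, so its tangent planes approach those of $D$ as $t\to0$. Hence it is $\omega$-symplectic. Its components have trivial normal bundle and are orthogonal to $K_M$, so they are tori.

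A union $T$ of several level sets represents any further multiple of $D$. For a sufficiently divisible multiple, the relevant power of the canonical bundle is an ordinary line bundle on $X$ and has the same integral Chern class as the line bundle of $T$. The two bundles are then isomorphic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $X$ is connected and, by Theorem \ref{thm:JP}, that $K_X\neq0$. Suppose that $\eorb(X)<0$. Take $m\geq3$ and a section $s_T$ as in Proposition \ref{prop:tori}. Let $Y\to X$ be the cyclic cover defined by $y^m=s_T$ in the $\nu$-th power of the canonical orbifold line bundle.

The cover is totally ramified along $T$, so $Y$ is connected. It is symplectic, and the ramification locus $\tilde T$ is a union of symplectic tori of square zero \cite{Gom98}. The isotropy groups over $p$ are $\Gamma_p\cap\mathrm{SU}(2)$, so $Y$ has only rational double points. Moreover,
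\[
K_Y=(m-1+\nu)\tilde T,\qquad\eorb(Y)=m\,\eorb(X).
\]
The minimal resolution $\tilde Y$ is crepant, so $K_{\tilde Y}\neq0$ and $K_{\tilde Y}^2=0$. We have $\eorb(Y)=e(\tilde Y)-\sum_p\delta_p$, where $p$ runs over the singular points of $Y$.

As in \cite[Lemma 3.2]{JP26}, we have $e(\tilde Y)=\frac32(b_2^--b_2^+)$ and $\sum\delta_p\leq\frac32\sum\ell_p\leq\frac32b_2^-$. Hence $m\,\eorb(X)\geq-\frac32b_2^+(\tilde Y)$. Taking $m$ large gives $b_2^+(\tilde Y)>1$.

Choose a compatible $J$ on $\tilde Y$ for which $\tilde T$ and the exceptional spheres are holomorphic. Then $K_{\tilde Y}$ is nonnegative on every $J$-curve. The exceptional spheres are orthogonal to $I$ by Lemma \ref{lem:isotropic}. Proposition \ref{prop:ADE} now gives $\eorb(Y)\geq0$, a contradiction.
\end{proof}

\section{Reducible monopoles}\label{sec:reducible}

We return to the setting of Section \ref{sec:prelim}. We will use the following observation repeatedly.

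\begin{lemma}\label{lem:coprime}
A bundle $E$ with $c_1(E)\cdot\ff=1$ is not a sum of two nonzero bundles of equal slope. If $\fh$ is injective, every instanton on $E$ is irreducible.
\end{lemma}

\begin{proof}
A summand of rank $k$ and slope $\mu(E)$ would have $c_1\cdot\ff=k/\operatorname{rank}E$, which is not an integer. Parallel summands of an instanton have the same value of $\fh(\mu)$.
\end{proof}

Let $W$ be a bundle of rank $n\geq2$ with $c_1(W)\cdot\ff=1$. Write $\cF_{\det}$ for the self-dual curvature of the fixed connection on $\det W$. A \emph{configuration} is a triple $(A,s,\Phi)$ at some level of $W$, where $s\geq0$ and $\Phi$ is a section of $S^+\otimes W$ with $\|\Phi\|_{L^2}=1$. Its span is the span of $\Phi$. We consider the equations
\begin{equation}\label{eq:monopole}
\cD_A\Phi=0,\qquad\bigl(\cF_A-s\,q(\Phi)-\fr\bigr)_0=0 .
\end{equation}
Here $\fr$ is a \emph{correction term}. This means that it assigns to each configuration with span $V$ a continuous section of $\operatorname{Herm}_0(S^+)\otimes\operatorname{Herm}(V)$, subject to the following conditions:
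\begin{itemize}[leftmargin=2em]
\item it is uniformly bounded and vanishes when $s=0$;
\item it is gauge equivariant and is invariant under $\Phi\mapsto e^{it}\Phi$;
\item it is smooth at each level, with compact derivative;
\item it converges almost everywhere along convergent sequences.
\end{itemize}

By \eqref{eq:weitz} and \eqref{eq:quadratic}, every solution satisfies
\begin{equation}\label{eq:sbound}
s\leq C(1+\sup|\fr|).
\end{equation}
Lemma \ref{lem:moser} then bounds $\Phi$, and hence $\cF_A$. Thus every sequence of solutions has a convergent subsequence, even if $\fr$ varies in a uniformly bounded family. In particular, parallel subbundles of solutions represent only finitely many classes.

Suppose that the span is a line bundle $V$. Put $B=A|_V$ and write $\fr=\fr_V\otimes\Pi_V$. The curvature equation then says that $A|_{V^\perp}$ is an instanton and that
\begin{equation}\label{eq:line}
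\cF_B=\tfrac{n-1}n\bigl(s\,q(\Phi)+\fr_V\bigr)+\tfrac1n\cF_{\det}.
\end{equation}
In this situation we put $\phi=\sqrt{(n-1)s/n}\,\Phi$.

\begin{proposition}\label{prop:reducible}
There is a correction term with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If a solution of \eqref{eq:monopole} at any level has span $V\neq W$, then $V$ is a line bundle, $(B,\phi)$ solves \eqref{eq:SW} with $L=c_1(V)\in\cE$, and $A|_{V^\perp}$ is irreducible.
\item Equation \eqref{eq:line} agrees with the second equation in \eqref{eq:SW} whenever $(B,\phi)$ is $C^0$-close to a pair occurring in \textup{(a)} or to the canonical solution.
\end{enumerate}
\end{proposition}

\begin{proof}
For a Hermitian endomorphism $Q$ of $W$, define $\mathbf c(Q)\in H^2(M;\mathbb R)$ by
\[
\mathbf c(Q)\cdot[\alpha]=\frac i{2\pi}\int_M\tr(QF_A)\wedge\alpha\qquad(\alpha\text{ harmonic}).
\]
If $V$ is parallel, then $\mathbf c(\Pi_V)=c_1(V)$. Along a convergent sequence the curvatures converge weakly in $L^2$, so $\mathbf c(Q)$ converges whenever $Q$ converges in $L^2$. For $L\in\Lambda$, fix a bump function $v_L:H^2(M;\mathbb R)\to[0,1]$ that equals one near $L$. We take the supports to be disjoint.

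\smallskip
\emph{Step 1: spans of rank one.}
Let $\cS_1$ be the finite set consisting of $0$ and the classes of the rank one spans of solutions with $\fr=0$. For $L\in\cS_1$, choose a smooth path $\gamma_L$ from $\frac1n\cF_{\det}$ to $\eta_L$ whose harmonic part never equals $\fh(L)$. This is possible because $b_2^+>1$ and neither endpoint has harmonic part $\fh(L)$. For the initial point this follows from $L\neq\mu(W)$.

Parametrize the paths so that $\gamma_L(s)=\eta_L$ for $s\geq s_0$. We take $s_0$ so small that every solution of
\begin{equation}\label{eq:path}
\cF_B=\tfrac{n-1}ns\,q(\Phi)+\gamma_L(s),\qquad\|\Phi\|_{L^2}=1,
\end{equation}
in the class $L$ has $s>s_0$. Such an $s_0$ exists, as one sees by comparing harmonic parts and using $\|q(\Phi)\|_{L^1}\leq1$.

Choose a smooth function $\lambda(t)\geq\max(t,\frac12)$ with $\lambda(t)=t$ for $t\geq1$. Put $\Pi=H_m/\lambda(\tr H_m)$ and
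\[
\fr:=\frac n{n-1}\sum_{L\in\cS_1}v_L\bigl(\mathbf c(\Pi)\bigr)\bigl(\gamma_L(s)-\gamma_L(0)\bigr)\otimes\Pi .
\]
This is a correction term, and it is bounded independently of $m$. For solutions with span of rank one, $B$ is abelian with bounded $\cF_B$ and lies in one of finitely many classes. The pairs $(B,\Phi)$ therefore lie in a set that is $C^0$-compact modulo gauge and independent of $m$. We add the canonical solution to this set.

By Dini's argument, $\tr H_m>1$ everywhere on $M$ for all pairs in the set, once $m$ is large. Then $\Pi=\Pi_V$ and $\mathbf c(\Pi)=c_1(V)$ for these pairs and for all nearby ones. If a solution had $c_1(V)\notin\cS_1$, then $\fr$ would vanish on it, contrary to the definition of $\cS_1$. Thus \eqref{eq:line} becomes \eqref{eq:path}, and so $s>s_0$ and $(B,\phi)$ solves \eqref{eq:SW}.

It follows that $c_1(V)\in\cE$. Hence $c_1(V^\perp)\cdot\ff=1$, and $A|_{V^\perp}$ is irreducible. This proves (b), and it proves (a) for spans of rank one. The terms added below vanish on all configurations with span of rank one.

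\smallskip
\emph{Step 2: an auxiliary problem.}
Let $1<k<n$, and assume that (a) holds for spans of rank less than $k$. Let $\cS_k$ be the finite set of classes of the rank $k$ spans of solutions. Since $b_2^+>1$, there is a harmonic $\eta$ such that no nonzero real multiple of $\eta$ lies in $\fh(H^2(M;\Q))$; we take $\eta\neq0$. For $R>0$ and $t\in[0,1]$, consider configurations with a parallel subbundle $V$ of rank $k$ that contains the span, and the equations
\begin{equation}\label{eq:aux}
\cD_A\Phi=0,\qquad\cF_A=s\,q(\Phi)+\fr-tR\,\eta\otimes\Pi_V+\xi\otimes1 .
\end{equation}
Here $\xi$ is determined by taking the trace. On $V^\perp$ the second equation reads $\cF_A=\xi\otimes1$.

We claim that every solution has span $V$ and has $s>0$. Suppose that the span is $V'\subsetneq V$, and let $V''$ be its orthogonal complement in $V$. Then $\fh(\mu(V'')-\mu(V^\perp))=-tR\eta$, which forces $t=0$. We then have a solution of \eqref{eq:monopole} with span of rank less than $k$ and with $V'^\perp$ reducible, contrary to (a). If $s=0$, then $\fh(\mu(V)-\mu(V^\perp))=-tR\eta$. This forces $\mu(V)=\mu(V^\perp)$, contrary to Lemma \ref{lem:coprime}.

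Next we claim that, for $R$ large, there is no solution with $t=1$ and $c_1(V)\in\cS_k$. Put $\Psi=\sqrt s\,\Phi$ and $\tau=\tr_Wq(\Psi)$, and write $\tau=kR\eta+\tau'$. The trace over $W$ gives $\xi=-\tau'/n+O(1)$ pointwise. The trace over $V^\perp$ shows that the harmonic part of $\xi$ is $O(1)$. Hence $\langle\tau',\eta\rangle_{L^2}=O(1)$. Also $\|\Psi\|_{L^2}^2=s=O(R)$ by \eqref{eq:sbound}. Now \eqref{eq:weitz} and \eqref{eq:quadratic} give, with $L^2$ norms and pairings,
\begin{align*}
0&\geq\|q(\Psi)\|^2-R\langle\eta,\tau\rangle+\langle\xi,\tau\rangle-O(R)\\
&\geq k(k-1)R^2\|\eta\|^2+\bigl(1-\tfrac1n\bigr)\|\tau'\|^2-O(R).
\end{align*}
This is impossible for large $R$. We fix such an $R$.

\smallskip
\emph{Step 3: removing spans of rank $k$.}
Let $\cZ$ be the set of solutions of \eqref{eq:aux}, at all levels, with $t\in[0,1]$ and $c_1(V)\in\cS_k$. It is sequentially compact. By Step 2, $s$ is bounded below on $\cZ$, and Dini's argument gives $m_0$ with $\int\tr Q_{m_0}>k-\frac13$ on $\cZ$.

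Choose $u$, a smooth function of $s$ and $\int\tr Q_{m_0}$ with values in $[0,1]$. We require that $u=1$ on $\cZ$, and that $u=0$ when $s=0$ or $\int\tr Q_{m_0}\leq k-\frac23$. Put
\[
\fr_m:=\fr-R\,u\sum_{L\in\cS_k}v_L\bigl(\mathbf c(Q_m)\bigr)\,\eta\otimes Q_m .
\]
This correction term agrees with $\fr$ on configurations with span of rank less than $k$. We claim that, for large $m$, it has no solution with span of rank $k$.

Otherwise, take such solutions $x_m$, with spans $V_m$, converging to $(x,V)$. If $u(x)=0$, then $(x,V)$ solves \eqref{eq:aux} with $t=0$. If $u(x)>0$, then the span of $x$ has rank at least $k$, so it equals $V$. In that case, by monotonicity,
\[
\liminf_{m}\int\tr Q_m(x_m)\geq\sup_j\int\tr Q_j(x)=k .
\]
Since $0\leq Q_m(x_m)\leq\Pi_{V_m}$, it follows that $Q_m(x_m)\to\Pi_V$ in $L^2$.

In both cases $(x,V)$ solves \eqref{eq:aux}, with $t=u(x)$ if $c_1(V)\in\cS_k$ and with $t=0$ otherwise. If $t=0$, then $x$ solves \eqref{eq:monopole} and has span $V$ by Step 2, so $c_1(V)\in\cS_k$. Thus the solution always belongs to $\cZ$. Hence $t=u(x)=1$, contrary to the choice of $R$.

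Replacing $\fr$ by $\fr_m$ and inducting on $k$ completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:instantons}}\label{sec:induction}

\subsection{The bundles}
Choose $v\in I^\perp$ with $\chi_h+\frac12v^2\leq0$. If $\chi_h\leq0$, take $v=0$. If $\chi_h>0$, then $b_2^-=b_2^++8\chi_h>\operatorname{rank}I$, so $I^\perp$ contains negative vectors. Given $N$ and $y$, put
\[
L_0:=c_0+y-\tbinom N2v,\qquad L_j:=jv+k_j\ff\quad(1\leq j<N).
\]
For $1\leq j<k$, the number $d_{jk}:=-\chi(L_k-L_j)=-\chi((k-j)v)$ is nonnegative. Since $\chi(L_j-L_0)=\chi(jv-L_0)-k_j$, there are unique integers $k_j$ with
\begin{equation}\label{eq:recursion}
\sum_{i=0}^{j-1}\chi(L_j-L_i)=-1\qquad(1\leq j<N).
\end{equation}
Represent the $L_j$ by line bundles, and put $E_n=L_0\oplus\dots\oplus L_{n-1}$. Then $c_1(E_n)\cdot\ff=1$ and $c_1(E_N)\in c_0+y+I$. Using \eqref{eq:recursion} and $\chi(-a)=\chi(a)+K\cdot a$, we find $\chi(E_N,E_N)=N\chi_h-(N-1)(K\cdot c_0+2)$. Therefore
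\begin{equation}\label{eq:energy}
\kappa(E_N)=\frac{N-1}{2N}\bigl(N\chi_h+K\cdot c_0+2\bigr).
\end{equation}
It suffices to find an instanton at some level of $E_N$.

For $1\leq j<k<N$, we choose connections $B_j$ on $L_j$ and complex subspaces
\[
\Theta_{jk}\subset C^\infty\bigl(\operatorname{Hom}(S^+\otimes L_k^{-1},S^-\otimes L_j^{-1})\bigr),\qquad\dim\Theta_{jk}=d_{jk},
\]
with the following property. For each of the finitely many solutions $(\cL,B,\phi)$ in Proposition \ref{prop:SW}, the map
\begin{equation}\label{eq:block}
W^{1,p}(S^+\otimes\cL L_kL_j^{-1})\oplus\Theta_{jk}\longrightarrow L^p(S^-\otimes\cL L_kL_j^{-1}),\qquad(\psi,\theta)\longmapsto\cD\psi+\theta\phi,
\end{equation}
is an isomorphism.

To see that this is possible, note that the Dirac operator in \eqref{eq:block} has index $-d_{jk}\leq0$. If it has a kernel, then it also has a cokernel. By unique continuation, a small change of $B_j$ then lowers the dimension of the kernel. Choosing $B_j$ generically in descending order of $j$ makes all these operators injective. Unique continuation also shows that the sections $\theta\phi$ surject onto the cokernel, so a generic $\Theta_{jk}$ works.

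Finally, choose any connection $B_0$ on $L_0$, and give $\det E_n$ the connection $B_0\otimes\dots\otimes B_{n-1}$.

\subsection{The equations}
Let $E$ be a bundle of rank $n\leq N$ with a fixed determinant connection. The unknowns are a connection $A$, sections $\Phi_j$ of $S^+\otimes E\otimes L_j^{-1}$ for $1\leq j<n$, and elements $\theta_{jk}\in\Theta_{jk}$ for $j<k<n$. They are normalized by
\[
\|\Phi_j\|_{L^2}^2+\sum_{k}|\theta_{jk}|^2=1\qquad(1\leq j<n).
\]
The equations are
\begin{equation}\label{eq:I}
(\cF_A)_0=\fp,\qquad\cD_A\Phi_j+\sum_{j<k<n}\theta_{jk}\Phi_k=\fq_j,\tag{$\mathrm I_n$}
\end{equation}
where $(\fp,\fq_j)$ is a perturbation described below. For $n=1$ the connection is fixed and there is exactly one solution.

We divide by the gauge group and by the torus $(S^1)^{n-1}$, which multiplies $\Phi_j$ by $t_j$ and $\theta_{jk}$ by $t_jt_k^{-1}$. A diagonal copy of $\Z_n$ acts trivially, and we let $\mathcal G$ be the quotient of the product group by it. From now on, the \emph{span} is that of $\Phi_{n-1}$. If the span is full, then the stabilizer in $\mathcal G$ is trivial. Indeed, its gauge part must be scalar, and the normalization then determines the $t_j$ in descending order.

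The expected real dimension of the space of solutions is $2d(E)$, where
\[
d(E)=\chi_h-\chi(E,E)+\sum_{j=1}^{n-1}\bigl(\chi(L_j,E)-1\bigr)+\sum_{1\leq j<k<n}d_{jk}.
\]
We have $\chi(E_n,E_n)-\sum_{j\geq1}\chi(L_j,E_n)=\chi(L_0,E_n)$, so \eqref{eq:recursion} gives $d(E_n)=0$. More generally, let $\ch(E)=\ch(E_n)+\beta$, where $\beta=-L+\ell[\mathrm{pt}]$ and $L\in I$. Then $d(E)=-\chi(L_0,\beta)-\chi(\beta,E_n)-\chi(\beta,\beta)$, that is,
\begin{equation}\label{eq:dimension}
d(E)=-2c_0\cdot L-(n+1)\ell .
\end{equation}

We now describe the perturbations. A \emph{coefficient} is a smooth function $u$ of the $\theta_{jk}$ and of finitely many integrals $\int_Mg\bigl(x,(\langle\sigma_a,\sigma_b\rangle)_{a,b}\bigr)$. Here $g$ is smooth, and the $\sigma_a$ are transported sections of the $\Phi_j$. An \emph{admissible perturbation} is a finite sum of torus-equivariant terms of two kinds:
\begin{itemize}[leftmargin=2em]
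\item $u\,w\otimes\sigma$ in $\fq_j$, where $w$ is a smooth section of $S^-\otimes L_j^{-1}$;
\item the Hermitian part of $u\,w\otimes[\sigma_1\sigma_2^*,\sigma_3\sigma_4^*]$ in $\fp$, where $w$ is a smooth section of $\operatorname{Herm}_0(S^+)$.
\end{itemize}
Its \emph{size} is the sum of the numbers $\sup|u|\sup|w|$, where $\sup|u|$ is taken over all arguments with $|\theta_{jk}|\leq1$ and $|\sigma_a|\leq1$.

These formulas make sense in every rank. The term $\fp$ is trace-free. If the spinors involved lie in a parallel subbundle, then the perturbation is the one for that subbundle, extended by zero. For a perturbation of size $\epsilon$ and any parallel subbundle $V$, we have
\begin{equation}\label{eq:size}
\|\Pi_V\fq_j\|_{L^\infty}\leq\epsilon\max_k\|\Pi_V\Phi_k\|_{L^\infty},
\end{equation}
where $k$ runs over the spinors that occur in the formula.

For $n\geq2$, let $\fr$ be the correction term of Proposition \ref{prop:reducible} for $W=E_n\otimes L_{n-1}^{-1}$ and $\Phi=\Phi_{n-1}$. On the levels of $E_n$ we also consider
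\begin{equation}\label{eq:II}
\bigl(\cF_A-s\,q(\Phi_{n-1})-\fr\bigr)_0=\fp,\qquad\cD_A\Phi_j+\sum_{j<k<n}\theta_{jk}\Phi_k=\fq_j,\tag{$\mathrm{II}_n$}
\end{equation}
with $s\geq0$. This system restricts to \eqref{eq:I} at $s=0$. Its expected dimension at level $\ell$ is $1-2(n+1)\ell$.

Both systems are compact in the sense of Section \ref{sec:prelim}, uniformly for perturbations of bounded size. Indeed, \eqref{eq:weitz} and \eqref{eq:quadratic} bound $s$. Lemma \ref{lem:moser} then bounds $\Phi_{n-1}$, hence $\cF_A$, and then the other $\Phi_j$ in descending order.

Suppose that $c_1(E)\cdot\ff=1$. By compactness and Lemma \ref{lem:coprime}, all solutions of \eqref{eq:I} at all levels of $E$ are irreducible when the perturbation is small. In particular, they have full span.

\begin{lemma}\label{lem:transversality}
For either system, the following can be achieved by adding an arbitrarily small admissible perturbation that vanishes wherever the span is not full.
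\begin{enumerate}[label=\textup{(\alph*)}]
\item The equations become regular near a given compact set of solutions with full span at one level. For \eqref{eq:II}, so does their restriction to $s=0$.
\item If all solutions at levels $\ell\geq\ell_0$ have full span, and the expected dimensions at these levels are negative, then these solutions are removed.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x$ be a solution with full span. For each $j$ there is a coefficient $u_j$ of weight $t_jt_{n-1}^{-1}$ with $u_j(x)\neq0$. If $\Phi_j\neq0$, pair a transported section of $\Phi_j$ with one of $\Phi_{n-1}$. If $\Phi_j=0$, multiply a nonzero coordinate of some $\theta_{jk}$ by $u_k$.

Choose $m$ with $\int\tr Q_m>n-\frac13$ at $x$. Let $u$ be a function of this integral that is nonzero at $x$ and vanishes when the integral is at most $n-\frac23$. The transported sections of $\Phi_{n-1}$ span $E$ at every point. Hence the terms with coefficient $uu_j$ in $\fq_j$, and with coefficient $u$ or $iu$ in $\fp$, span a dense subspace of the target at $x$.

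Finitely many such terms therefore span the cokernels along a compact set. Part (a) follows from the Sard--Smale theorem.

For (b), only finitely many levels carry solutions. The solutions at the highest of these levels form a compact set. By (a) and compactness, a small generic perturbation removes them. Again by compactness, they do not reappear under sufficiently small further perturbations. Now descend through the levels.
\end{proof}

\subsection{The induction}

\begin{proposition}\label{prop:odd}
For $1\leq n\leq N$, there are admissible perturbations of arbitrarily small size for which \eqref{eq:I} has no solutions at the levels $\ell\geq1$ of $E_n$, and has an odd number of solutions at level zero, all of them regular.
\end{proposition}

\begin{proof}
The case $n=1$ is trivial. Let $n\geq2$, and let $\pi$ be a perturbation of size $\epsilon$ for rank $n-1$. We use the same formulas in \eqref{eq:II}, with $\fq_{n-1}=0$.

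\smallskip
\emph{Step 1: solutions whose span is not full.}
We claim that, if $\epsilon$ is small, every such solution is a \emph{product}, in the following sense:
\begin{itemize}[leftmargin=2em]
\item the span is a line bundle $V=\cL\otimes L_{n-1}$, and $\cL$ carries a solution of \eqref{eq:SW};
\item for $j<n-1$, we have $\Pi_V\Phi_j=0$ and $\theta_{j,n-1}=0$;
\item the remaining data solve $(\mathrm I_{n-1})$ on $E'=V^\perp$, with perturbation $\pi$.
\end{itemize}

Take a sequence of solutions with $\epsilon\to0$ and with proper spans. Its limit solves \eqref{eq:monopole}, and has a proper parallel subbundle containing the span. By Proposition \ref{prop:reducible}(a), this subbundle is a line bundle and carries a solution of \eqref{eq:SW}. The spans in the sequence are therefore eventually line bundles. Being abelian, their connections do not bubble, so the data on them converge in $C^0$ on all of $M$. Thus the maps \eqref{eq:block} with $k=n-1$ have uniformly bounded inverses along the sequence.

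Put $\psi_j=\Pi_V\Phi_j$ for $j<n-1$. Projecting the $j$-th Dirac equation to $V$ gives
\[
\cD\psi_j+\theta_{j,n-1}\Phi_{n-1}=-\sum_{j<k<n-1}\theta_{jk}\psi_k+\Pi_V\fq_j .
\]
By \eqref{eq:size} and descending induction on $j$,
\[
\|\psi_j\|_{L^\infty}+|\theta_{j,n-1}|\leq C\epsilon\max_k\|\psi_k\|_{L^\infty}.
\]
For small $\epsilon$, all these quantities vanish. Then $\fp$ is a trace-free endomorphism of $E'$, so the equations split into \eqref{eq:line} and $(\mathrm I_{n-1})$. The claim follows from Proposition \ref{prop:reducible}(b).

\smallskip
\emph{Step 2: only the canonical solution contributes.}
Consider a product at level $\ell$, and put $L=c_1(\cL)\in\cE$. Since $L^2=L\cdot L_{n-1}=0$, we have
\[
\ch(E')=\ch(E_{n-1})-L+\ell[\mathrm{pt}].
\]
If $L\neq0$, then $d(E')<0$ by \eqref{eq:c0} and \eqref{eq:dimension}. For $n=2$ this case cannot occur, since $d=0$ for every line bundle. For $n>2$, there are finitely many solutions of \eqref{eq:SW}, and each determines the determinant connection of $E'$.

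Start with a small $\pi$ given by the induction hypothesis. By Lemma \ref{lem:transversality}(b), we can change it slightly so that all products with $L\neq0$ disappear. The induction hypothesis is preserved, by compactness and the implicit function theorem.

If $L=0$, then $\cL$ carries the trivial connection, so $E'$ is a level of $E_{n-1}$ with its prescribed determinant connection. Conversely, by Proposition \ref{prop:reducible}(b), every solution of $(\mathrm I_{n-1})$ gives such a product. Two products are equivalent exactly when the solutions on $E'$ are. Hence the solutions whose span is not full form an odd number of orbits $x_1,\dots,x_b$. They all lie at level zero and have $s>0$.

\smallskip
\emph{Step 3: removing the higher levels.}
At levels $\ell\geq1$, all solutions of \eqref{eq:II} have full span, and the expected dimension is negative. We remove them by Lemma \ref{lem:transversality}(b). This does not affect the $x_i$. The space $\mathcal M$ of solutions at level zero, modulo $\mathcal G$, is now compact.

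\smallskip
\emph{Step 4: counting the ends.}
The stabilizer of $x_i$ in $\mathcal G$ is a circle. It consists of pairs of scalars on $V$ and $E'$ and is parametrized by their ratio. It acts on the deformation complex with weights $0$ and $\pm1$.

Apart from the Lie algebra of the stabilizer, the weight zero part of the complex is an extension of the Seiberg--Witten complex of the canonical solution by the complex of $(\mathrm I_{n-1})$. Both of these are acyclic. Since the expected dimension is one and $\dim H^0=1$, we get $H^1\cong\C^{a+1}$ and $H^2\cong\C^a$ for some $a\geq0$, with the circle acting by scalars. A neighborhood of $x_i$ in $\mathcal M$ is therefore the quotient of the zero set of an equivariant Kuranishi map from a ball in $\C^{a+1}$ to $\C^a$.

Apply Lemma \ref{lem:transversality}(a) outside smaller concentric balls. We take the perturbation so small that the Kuranishi descriptions persist and no solutions appear at higher levels. Now remove from $\mathcal M$ a ball of generic intermediate radius around each $x_i$. What remains is a compact $1$-manifold.

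Its boundary points near $x_i$ are the zeros of a transverse section of $\mathcal O(1)^{\oplus a}$ over $\mathbb{CP}^a$, so their number is odd. Its other boundary points are the solutions with $s=0$. These are the solutions of \eqref{eq:I} for a small admissible perturbation. They are regular, and their number is congruent to $b$ modulo two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:instantons}]
Let $g_0$ be the almost K\"ahler metric used so far. Let $g_1$ be a metric for which $\fh$ is injective. Since $b_2^+>1$, there is a path $g_t$ along which $\fh$ remains injective \cite[Section 4.3]{DK90}. We identify the spinor bundles along the path and consider $(\mathrm I_N)$ for the family $g_t$. For small perturbations, all its solutions are irreducible.

Suppose that no level of $E_N$ carries a $g_1$-instanton. By compactness, $(\mathrm I_N)$ then has no solutions at $t=1$ for small perturbations. Take a sufficiently small perturbation from Proposition \ref{prop:odd}. The proof of Lemma \ref{lem:transversality} applies to the family, whose expected dimension at level $\ell$ is $1-2(N+1)\ell$. After a further small perturbation, we obtain a compact $1$-manifold with an odd number of boundary points at $t=0$ and none at $t=1$. This is impossible.

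Hence some level of $E_N$ carries a $g_1$-instanton. Metrics such as $g_1$ are dense \cite[Section 4.3]{DK90}, so Uhlenbeck compactness gives the same conclusion for every metric. The energy bound is \eqref{eq:energy}.
\end{proof}

\end{document}
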